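\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\DMC}{\textsc{Directed Multiway Cut}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\opt}{\mathrm{opt}}

\title{Below Factor Two: An Approximation Scheme for\\ Multiway Cut on Planar Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bateni et al.~[{\em SODA 2012}\,] showed that a cheapest set of edges separating the terminals of an undirected planar graph from each other can be approximated within $1+\ve$ in polynomial time. For the directed problem the best published ratio is $2$, due to Naor and Zosin~[{\em FOCS 1997}\,]. This ratio is optimal on general digraphs under the Unique Games Conjecture, and the natural linear program has integrality gap $2$ even on planar digraphs.

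We give a deterministic polynomial time approximation scheme for \DMC{} on planar digraphs. It allows any number of terminals and arbitrary costs on vertices or arcs. The algorithm first modifies the instance so that isolating all terminals one at a time costs only a constant times the optimum, and then splits it by a layering that respects directed paths. Each part is solved by dynamic programming over sparse integer vectors that describe circulations in the dual graph. The analysis rests on a topological lemma: disjoint curves drawn over a planar map of bounded radius can be reconnected, creating few loose ends, so that the drawing has bounded treewidth.
\end{abstract}

\section{Introduction}

In a multiway cut problem we are given a graph with a set of terminals, and we have to separate every terminal from every other at minimum cost. Dahlhaus et al.~\cite{DJPSY} proved that the undirected edge version is NP-hard on planar graphs when the number of terminals is part of the input. Bateni, Hajiaghayi, Klein and Mathieu~\cite{BHKM} complemented this with a polynomial time approximation scheme (PTAS). We study the most general of the standard versions of the problem.

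\begin{quote}
\DMC: Given a digraph $D$, a set $T\subseteq V(D)$ of terminals and costs $c:V(D)\setminus T\to\mathbb{Z}_{\ge0}$, find a cheapest set $X\subseteq V(D)\setminus T$ that meets every directed path from one terminal to another.
\end{quote}

Arc costs are modelled by subdividing arcs, and undirected edges by pairs of opposite arcs. Both operations preserve planarity.

Naor and Zosin~\cite{NZ} gave a $2$-approximation on general digraphs, and Lee~\cite{Lee} showed that no smaller constant is possible under the Unique Games Conjecture. Chekuri and Madan~\cite{CM} obtained the same factor from the natural distance relaxation. They also proved that this relaxation has integrality gap $2$ on planar digraphs with two terminals. For the more general multicut problem, planarity is known to help in digraphs and gives polylogarithmic ratios~\cite{KS,CJ}. For \DMC{} we know of no published ratio below $2$ on planar digraphs.

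Approximation schemes for undirected planar problems, such as the spanner based scheme of~\cite{BHKM} and the recent ones of Le~\cite{Le}, move the solution to a few portals by means of short detours. A cut is a system of curves in the dual graph, and a detour has to walk to the portal and back. In the dual of a digraph one of these two walks may be free and the other prohibitively expensive. There is a second obstacle. For undirected edge cuts, the minimum isolating cuts of the terminals cost at most twice the optimum in total. In a digraph no constant bound holds, because one cheap vertex can isolate many terminals at once.

\medskip\noindent\textbf{Our contribution.}
We show that for every fixed $\ve>0$, \DMC{} on planar digraphs has a deterministic polynomial time $(1+\ve)$-approximation (Theorem~\ref{thm:main}). By~\cite{DJPSY}, ratio $1$ is impossible unless $\mathrm{P}=\mathrm{NP}$. The proof has two steps.

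\smallskip\noindent\textbf{Cheap terminals and layering.}
At a loss of $1+\ve$ we pass to an instance in which the isolating cuts do cost only a constant times the optimum. We can then afford to give up on a small weighted fraction of the terminals and isolate them directly. Next we split the digraph into slabs, using the shifting technique of Baker~\cite{Baker} on the alternating layers of Thorup~\cite{Thorup}. In a slab every terminal has a path to a common root, and on average this path meets the optimal cut a bounded number of times. Both reductions must work for an unknown optimum. For this we use the round-or-cut method~\cite{CFLP}, which plays the role that the minimax principle has in~\cite{Racke,Le}.

\smallskip\noindent\textbf{Circulations and rewiring.}
In a slab we certify that a system of dual curves separates the terminals by counting its signed crossings with the root paths. Describing planar cuts through crossings with a tree is an established idea~\cite{PP,BHKM,CdV}. The difficulty here is that the crossings are bounded only on average, and the algorithm does not know which paths are crossed often. We let the dynamic program cancel crossings against each other and pay for those that remain. Our main combinatorial result, Lemma~\ref{lem:rewire}, shows that a cheap cancellation of bounded treewidth always exists. The cut itself is never moved, so no portals are needed.

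\section{Preliminaries}

Digraphs have no loops, and undirected graphs may have parallel edges. A {\em terminal path} is a directed path between two distinct terminals. A {\em multiway cut} is a set of non-terminals meeting all terminal paths. We assume that one exists and denote the minimum cost by $\opt(D)$. For a terminal $t$, take a cheapest set of non-terminals meeting all terminal paths that start at $t$, and a cheapest one for the paths that end at $t$. Their union is the {\em guard} of $t$, and the sum of their costs is the {\em penalty} $\pi(t)$. Both are found by minimum cut computations. For a set $Z$ of terminals we write $\pi(Z)=\sum_{t\in Z}\pi(t)$.

The set of {\em labels} is $\Lambda=T\cup\{\bot,\top\}$. It is ordered by $\bot<t<\top$ for all $t\in T$, with distinct terminals incomparable. This order is a lattice.

Plane graphs are drawn on the sphere, so the faces of a connected plane graph are open discs. The {\em radial distance} is the distance in the vertex--face incidence graph. We write $\tw(G)$ for the treewidth of $G$. The next lemma is a standard consequence of the planar grid theorem~\cite{RST}.

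\begin{lemma}\label{lem:peel}$[\star]$\footnote{Statements marked $[\star]$ are proved in the appendix.}
Let $G$ be a plane graph, and let $Y$ be a set of vertices within radial distance $a$ of some fixed vertex or face. Then $\tw(G)=\cO(\tw(G-Y)+a+2)$.
\end{lemma}

The empty graph has {\em treedepth} $0$. A graph has treedepth at most $d$ if deleting one vertex from each component can leave a graph of treedepth at most $d-1$. The order of these deletions is an {\em elimination order}. A path in a graph of treedepth at most $d$ has fewer than $2^d$ vertices.

\begin{lemma}[Dvo\v{r}\'ak and Sereni~\cite{DS}]\label{lem:td}
For every $\delta>0$ there is an integer $d$ such that every planar graph $G$ has a probability distribution on sets $Y\subseteq V(G)$ for which $G-Y$ always has treedepth at most $d$, and each vertex lies in $Y$ with probability at most $\delta$.
\end{lemma}

We use the round-or-cut method in the following form.

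\begin{lemma}\label{lem:list}$[\star]$
Let $Q$ be an explicitly given rational polytope. Suppose that a polynomial time procedure maps each rational $x\in Q$ to an object and an affine function $g$ with $g(x)\le1$, where the encoding length of $g$ is polynomially bounded independently of $x$. Then in polynomial time we can compute a list of outputs of the procedure such that every $x^*\in Q$ satisfies $g(x^*)<2$ for some output on the list.
\end{lemma}

\section{Step I -- Cheap Terminals and Layering}

Throughout this section $q\ge2$ is a fixed integer, $\kappa=20\cdot8^q$, and $B$ is a positive integer. We begin by bounding the total penalty.

\begin{lemma}\label{lem:light}
Given a planar instance $D$ with $\opt(D)\le B$, we can compute in polynomial time a list of planar instances $D'$, with the same non-terminals and costs, such that
\begin{itemize}
\setlength{\itemsep}{-2pt}
\item every multiway cut of every $D'$ is a multiway cut of $D$;
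\item in every $D'$ the penalties sum to at most $\kappa B$;
\item some $D'$ has $\opt(D')\le\opt(D)+2B/q$.
\end{itemize}
\end{lemma}

\begin{proof}
We define a polytope $Q$. For each vertex $v$ it has a variable $y_v\in[0,1]$ and two probability distributions $\mu_v^-,\mu_v^+$ on $\Lambda$. For a terminal $t$ both distributions are concentrated on $t$, and $y_t=0$. We require $\sum_v c(v)y_v\le B$. For every set $U$ of the form $\{\top\}$, $\{t,\top\}$, $\Lambda\setminus\{\bot\}$ or $\Lambda\setminus\{\bot,t\}$ we require
\[
\mu_u^+(U)\le\mu_v^-(U)\ \text{ for all arcs }uv,\qquad
\mu_v^-(U)-\mu_v^+(U)\le y_v\ \text{ for all vertices }v .
\]
These constraints are symmetric under reversing all arcs while exchanging $-$ with $+$ and $\bot$ with $\top$.

An optimal cut $O$ gives a point $x^*\in Q$ as follows. Let $y$ be the indicator of $O$. Let $\lambda^-(v)$ be the join of the terminals that reach $v$ in $D-(O\setminus\{v\})$. Put $\lambda^+(v)=\bot$ for $v\in O$ and $\lambda^+(v)=\lambda^-(v)$ otherwise, and concentrate $\mu_v^\pm$ on $\lambda^\pm(v)$.

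Now let $x\in Q$ be arbitrary, and let $\theta\in[\theta_0,1/4]$ with $\theta_0=8^{-q}/4$. Call $v$ {\em high} if $\mu_v^-(\top)\ge1-\theta$, and {\em low} if $\mu_v^+(\bot)\ge1-\theta$. Terminals are neither. Define
\[
Y_\top=\{v\text{ high}:\mu_v^+(\top)<1-\theta\},\qquad
Y_\bot=\{v\text{ low}:\mu_v^-(\bot)<1-\theta\}.
\]
A vertex $v$ lies in $Y_\top$ for an interval of values $\theta$ of length at most $y_v$, and likewise for $Y_\bot$. So $f(\theta)=c(Y_\top)+c(Y_\bot)$ has integral at most $2B$. Since $\int_{\theta_0}^{1/4}d\theta/\theta>2q$, some $\theta$ satisfies $\theta f(\theta)\le B/q$. We find such a value among $\theta_0$ and the breakpoints of $f$, and fix it.

To build $D'$, delete all arcs entering high vertices and all arcs leaving low vertices. Then give each high vertex $v$ a new terminal with a single arc to $v$, and each low vertex $v$ a new terminal with a single arc from $v$. The result is planar.

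Consider a terminal path of $D$. Cut it off after its first low vertex, if it has one, and start what remains at its last high vertex, if it has one. This subpath survives in $D'$ and extends to a terminal path there by adding only terminals. The first item follows.

If a terminal path of $D'$ starts at the new terminal of a high vertex $v$, then $v\in Y_\top$. Indeed, either $v$ is low, or the next vertex is an old vertex that is not high. In both cases $\mu_v^+(\top)<1-\theta$. Symmetrically, if the path ends at the new terminal of a low vertex $v$, then $v\in Y_\bot$. So the new terminals have total penalty at most $f(\theta)\le B/\theta$.

For an old terminal $t$ and $\tau\in(0,\theta/2)$, let
\[
Y_t=\{v\text{ not high}:\ \mu_v^-(\{t,\top\})\ge1-\tau>\mu_v^+(\{t,\top\})\}.
\]
This set contains no terminal. A terminal path of $D'$ starting at $t$ has no high vertex. Along it, the mass of $\{t,\top\}$ starts at $1$, does not drop on arcs, and is at most $\theta$ on leaving the last old vertex. Hence the path meets $Y_t$. If $\mu_v^-(\{t,\top\})>1-\theta/2$ holds for two terminals $t$, then $v$ is high. So each $v$ can belong to $Y_t$ for only one $t$, and for uniformly random $\tau$ it does so with probability at most $2y_v/\theta$. Thus $\sum_t c(Y_t)\le2B/\theta$ for some $\tau$. Paths ending at old terminals are symmetric. The total penalty is at most $5B/\theta_0=\kappa B$.

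Finally, apply Lemma~\ref{lem:list} with the object $D'$ and the function
\[
g=\frac qB\Big(\sum_{v\in Y_\top}c(v)\big(1-\mu_v^-(\top)\big)+\sum_{v\in Y_\bot}c(v)\big(1-\mu_v^+(\bot)\big)\Big),
\]
where the sets $Y_\top,Y_\bot$ are held fixed. We have $g(x)\le q\theta f(\theta)/B\le1$. Take an output with $g(x^*)<2$. Add to $O$ all $v\in Y_\top$ with $\lambda^-(v)\ne\top$ and all $v\in Y_\bot$ with $\lambda^+(v)\ne\bot$. This costs less than $2B/q$. Suppose that a terminal path of $D'$ avoids the enlarged set. The labels $\lambda^\pm$ of its old vertices never decrease. The first is $\top$ or the initial terminal, and the last is $\bot$ or the final terminal. This is impossible, which proves the third item.
\end{proof}

A {\em slab of depth $h$} is an instance together with a connected plane graph and a spanning tree of that graph. The plane graph consists of the underlying graph of the instance, a new vertex $\rho$, and some edges at $\rho$. For a terminal $t$, let $P_t$ be the tree path from $t$ to $\rho$, with $\rho$ removed. We require $P_t$ to be a concatenation of at most $h$ paths, each directed forwards or backwards.

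\begin{lemma}\label{lem:layer}
Let $D$ be a planar instance with an optimal cut $O$, where $c(O)\le2B$ and $\pi(T)>0$. Without knowing $O$, we can compute in polynomial time a list of pairs $(F,\mathcal S)$ as follows. The set $F$ consists of non-terminals, $\mathcal S$ is a family of induced subinstances that are slabs of depth $q+2$, and every terminal path meets $F$ or lies in a slab. Moreover, some pair satisfies
\[
c(F)+\sum_{S\in\mathcal S}c(O\cap S)\le c(O)+\frac{20B}{q},\qquad
\sum_{S\in\mathcal S}\ \sum_{t\in T\cap S}\pi(t)\big(1+|O\cap P_t|\big)\le(4q+10)\,\pi(T).
\]
\end{lemma}

\begin{proof}
Add a vertex $\rho$ with an arc to one vertex of each weak component. The digraph stays planar, and no terminal path uses $\rho$. Let $Q$ consist of the vectors $x\in[0,1]^{V(D)}$ that vanish on $T$ and satisfy $\sum_vc(v)x_v\le2B$. Fix $x\in Q$.

Put $V_j=\{\rho\}$ for $j\le0$. For odd $j\ge1$, obtain $V_j$ from $V_{j-1}$ by adding every vertex reached by a directed path from $V_{j-1}$ whose vertices outside $V_{j-1}$ have total $x$-weight at most $1$. For even $j\ge2$ do the same with paths directed towards $V_{j-1}$. As $x\le1$, all vertices are included after $\cO(|V(D)|)$ steps. Attach each {\em layer} $V_j\setminus V_{j-1}$ to $V_{j-1}$ by a shortest path forest. This gives a spanning tree in which every $V_j$ is connected. A tree path to $\rho$ passes through each layer along at most one directed path, of weight at most $1$.

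For $j\ge1$, let $d(v)$ be the least $x$-weight outside $V_j$ of a directed path from $V_j$ to $v$. For $\tau\in(0,1)$ consider the set
\[
\{v\notin V_j:\ d(v)-x_v\le\tau<d(v)\}.
\]
Vertices with $d(v)\le1$ lie in $V_{j+2}$. So this set meets every directed path from $V_j$ to the complement of $V_{j+2}$, and it is contained in $V_{j+4}\setminus V_j$. It contains no terminal, and for uniformly random $\tau$ it contains $v$ with probability at most $x_v$. Choose the cheapest such set, do the same for the opposite direction, and let $F_j$ be the union of the two. Then $\sum_jc(F_j)\le8\sum_vc(v)x_v\le16B$.

For each residue $s$ modulo $q$ we form one pair. Let $F$ be the union of the sets $F_j$ with $j\equiv s$. The slabs are induced by the nonempty sets $V_{j+q+2}\setminus V_j$ with $j\equiv s$. Contracting $V_j$ to $\rho$ shows that each has depth $q+2$. Given a terminal path avoiding $F$, take the largest $j\equiv s$ for which it avoids $V_j$. The path meets $V_{j+q}$ and avoids $F_{j+q}$, so it stays in $V_{j+q+2}$. Hence it lies in a slab.

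Every vertex lies in at most two slabs, and it lies in two for at most two residues. Averaging over $s$ gives the first inequality for some residue, whatever $x$ is.

Let $\widehat P_t$ be the set of vertices other than $\rho$ on the tree path from $t$ to $\rho$ that lie in the layer of $t$ or in the $q+1$ preceding layers. It contains $P_t$ for every slab containing $t$, and $x(\widehat P_t)\le q+2$. Apply Lemma~\ref{lem:list} with the $q$ pairs as the object and with
\[
g(x')=\sum_t\pi(t)\,x'(\widehat P_t)\Big/\big((q+2)\pi(T)\big).
\]
For some output, $g$ is below $2$ at the indicator of $O$. All $q$ pairs of that output satisfy the second inequality.
\end{proof}

Slabs are handled by the following lemma, which we prove in Section~\ref{sec:slab}.

\begin{lemma}\label{lem:slab}
Fix $h$ and $\eta>0$. Given a slab of depth $h$ and nonnegative numbers $\pi(t)$ for its terminals, we can find in polynomial time a set $X$ of non-terminals and a set $Z$ of terminals with the following properties. The set $X$ meets every terminal path with both ends outside $Z$, and every multiway cut $O$ of the slab satisfies
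\[
c(X)+\pi(Z)\le c(O)+\eta\sum_t\pi(t)\big(1+|O\cap P_t|\big).
\]
\end{lemma}

\begin{theorem}\label{thm:main}
For every fixed $\ve>0$, there is a deterministic polynomial time $(1+\ve)$-approximation algorithm for \DMC{} on planar digraphs.
\end{theorem}

\begin{proof}
The case $\opt(D)=0$ is recognized by deleting all vertices of cost zero. Otherwise we try all powers of two up to twice the total cost. So we may assume that $\opt(D)\le B<2\opt(D)$. Put $q=\max\{2,\lceil46/\ve\rceil\}$ and $\eta=1/(q(4q+10)\kappa)$.

We process every instance $D'$ given by Lemma~\ref{lem:light}. If its total penalty is zero, its guards form a solution of cost zero. Otherwise, for every pair $(F,\mathcal S)$ given by Lemma~\ref{lem:layer}, we apply Lemma~\ref{lem:slab} to each slab, with the penalties of $D'$. We take the union of $F$, all sets $X$, and the guards in $D'$ of all terminals in the sets $Z$. This is a multiway cut of $D'$, and therefore of $D$. We return the cheapest cut found.

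One of the instances has $\opt(D')\le\opt(D)+2B/q\le2B$. An optimal cut of $D'$ restricts to a multiway cut of each slab. For the pair promised by Lemma~\ref{lem:layer}, our solution therefore costs at most
\[
\opt(D')+20B/q+\eta(4q+10)\kappa B\ \le\ \opt(D)+23B/q\ \le\ (1+\ve)\opt(D).\qedhere
\]
\end{proof}

\section{Step II -- Circulations and Rewiring}\label{sec:slab}

Let $\Gamma$ be a connected plane graph. A {\em curve system} $\cC$ on $\Gamma$ is a finite family of pairwise disjoint, directed, simple curves, each open or closed. The curves avoid the vertices of $\Gamma$, cross its edges transversally at finitely many points, and have their ends inside faces. Each curve has an {\em owner} $t$, of weight $\pi(t)\ge0$. Crossings and ends inherit the owner and the weight of their curve. We write $W(\cC)$ for the total weight of the crossings and $E(\cC)$ for the total weight of the ends. Curves without crossings are ignored.

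The part of a curve between two consecutive crossings is a {\em chord}. The part between an end and the nearest crossing is a {\em stub}. The plane graph $\Gamma+\cC$ is obtained by subdividing $\Gamma$ at the crossings and adding the chords as edges. A {\em rewiring} of $\cC$ is a curve system with the same crossings, each keeping its direction and its owner.

We state the combinatorial lemma here and prove it in Section~\ref{sec:rewire}.

\begin{lemma}\label{lem:rewire}
For every $r\ge1$ and $\delta>0$ there is a constant $C$ with the following property. Let $\Gamma$ be a connected plane graph all of whose faces are within distance $r$ of a face $f_0$ in the dual graph. Then every curve system $\cC$ avoiding $f_0$ has a rewiring $\cC'$ avoiding $f_0$ such that
\[
\tw(\Gamma+\cC')\le C\qquad\text{and}\qquad E(\cC')\le C\cdot E(\cC)+\delta\, W(\cC).
\]
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:slab}}]
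Let $D$ be the digraph of the slab. We may assume that it has a terminal. In the plane graph of the slab, insert a new vertex in every face and join it to all corners of that face. In the resulting graph $H$, every face is a triangle with three distinct vertices. The dual of $H$ is cubic, and we identify its faces with the vertices of $H$.

Draw a small circle $\sigma$ inside the dual face $\rho$. For each terminal $t$, draw a curve $\gamma_t$ from $\sigma$ to the dual face $t$, following the tree path. Running these curves side by side makes them pairwise disjoint. Number the terminals $t_1,\dots,t_k$ in the order in which their curves leave $\sigma$. Subdivide the dual so that every edge is crossed at most once, and orient its edges arbitrarily. Call the result $K$. The boundary of every face $v$ of $K$ is a cycle, and we designate one of its edges to {\em pay for} $v$.

For every non-terminal $v$ of $D$ introduce a new label $*_v$, meaning that $v$ is deleted, and put $\Lambda_v=\Lambda\cup\{*_v\}$. For the other vertices of $H$ put $\Lambda_v=\Lambda$. We work with integer vectors. There is a unit vector $[z,\alpha]$ for every label $\alpha$ and every $z$ that is a vertex of $K$ or a terminal. There are further unit vectors $[0],\dots,[k]$. Write $\langle z;\alpha,\beta\rangle=[z,\beta]-[z,\alpha]$. An {\em item} has a vector and a cost, and there are three kinds.

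\begin{itemize}
\item {\em Edge items.} Let $s$ be an edge of $K$ from $p$ to $p'$, with face $u$ on its left and face $v$ on its right. There is an item for each pair of distinct labels $\alpha\in\Lambda_u$ and $\beta\in\Lambda_v$, subject to one restriction. If $s$ comes from an arc of $D$ and $\alpha,\beta\in\Lambda$, then the label at the tail of that arc must be smaller than the label at its head. The vector is $\langle p';\alpha,\beta\rangle-\langle p;\alpha,\beta\rangle$. We add $\langle t;\alpha,\beta\rangle$ to it if $\gamma_t$ crosses $s$ from left to right, and subtract this term if $\gamma_t$ crosses from right to left. The cost is the sum of $c(w)$ over those $w\in\{u,v\}$ for which the item uses $*_w$ and $s$ pays for $w$.
\item {\em Terminal items.} The item of $t_i$ has vector $\langle t_i;t_i,\bot\rangle+[i]-[i-1]$ and cost $0$.
\item {\em Waivers.} A waiver for $t$ has vector $\langle t;\alpha,\beta\rangle$, for any labels $\alpha,\beta$, and cost $\pi(t)$.
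\end{itemize}

A {\em certificate} is a multiset of items whose vectors sum to $[k]-[0]$.

\begin{claim}\label{cl:sound}
Given a certificate, let $X$ be the set of vertices $v$ such that $*_v$ occurs in one of its edge items, and let $Z$ be the set of terminals for which it has a waiver. Then $X$ meets every terminal path with both ends outside $Z$, and $c(X)+\pi(Z)$ is at most the cost of the certificate.
\end{claim}

\begin{proof}
Let $e_\alpha$ be the unit vector of the label $\alpha$. For each edge $s$ of $K$, add up $e_\beta-e_\alpha$ over the items on $s$. The coordinates $[p,\cdot]$ say that these sums form a vector valued circulation on $K$.

In this circulation, the label $*_v$ occurs only on the cycle bounding $v$, and all its occurrences have the same direction around that cycle. So if it occurs at all, then it occurs on every edge of the cycle, including the one that pays for $v$. This gives the cost bound.

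A circulation in a plane graph comes from a potential on the faces. So there is a vector valued function $\varphi$ on $V(H)$, with $\varphi(\rho)=e_\bot$, such that the circulation on each edge equals $\varphi(\text{right face})-\varphi(\text{left face})$. The coordinates $[0],\dots,[k]$ force each terminal item to occur exactly once. In the coordinates $[t,\cdot]$, the edge items contribute $\varphi(t)-e_\bot$, and the terminal item contributes $e_\bot-e_t$. Hence $\varphi(t)=e_t$ for $t\notin Z$.

Let $t,t'\notin Z$ be distinct, and let $\psi(v)$ be the sum of the coordinates $t$ and $\top$ of $\varphi(v)$. Then $\psi(t)=1$ and $\psi(t')=0$. By the restriction on edge items, $\psi(u)\le\psi(v)$ for every arc $uv$ of $D-X$. So $t$ does not reach $t'$ in $D-X$.
\end{proof}

A multiset of items is {\em $b$-narrow} if it can be placed on the leaves of a rooted binary tree so that the sum below every node has $\ell_1$-norm at most $b$.

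\begin{claim}\label{cl:dp}
For fixed $b$, the set of items used by a cheapest $b$-narrow certificate can be found in polynomial time, if such a certificate exists.
\end{claim}

\begin{proof}
There are polynomially many items, and polynomially many integer vectors of norm at most $b$. For such a vector $w$, let $\mathrm{val}(w)$ be the least cost of a $b$-narrow multiset with sum $w$. It is the minimum of the costs of the items with vector $w$ and of the numbers $\mathrm{val}(w')+\mathrm{val}(w'')$, where $w'+w''=w$ and both have norm at most $b$. Costs are nonnegative, so Knuth's extension of Dijkstra's algorithm~\cite{Knuth} computes these values in increasing order. Its back pointers are acyclic and give the items used.
\end{proof}

By Claims~\ref{cl:sound} and~\ref{cl:dp}, it remains to prove the following. For a multiway cut $O$, put $m_t=|O\cap P_t|$ and $\Sigma=\sum_t\pi(t)(1+m_t)$.

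\begin{claim}\label{cl:complete}
There is a constant $b=b(h,\eta)$ such that, for every multiway cut $O$, some $b$-narrow certificate costs at most $c(O)+\eta\Sigma$.
\end{claim}

\begin{proof}
Take $C$ from Lemma~\ref{lem:rewire} with $r=4$ and $\delta=\eta/(4h+8)$, and put $M=\lceil(4C+2)/\eta\rceil$. Call a terminal $t$ {\em good} if $m_t\le M$, and {\em bad} otherwise. The bad terminals have total weight at most $\Sigma/M$.

\smallskip\noindent{\em The labelling.}
Let $O_1$ be an inclusion-minimal subset of $O$ that meets all terminal paths with two good ends. Give each $v\in O_1$ the label $*_v$. For each good $t$, give the label $t$ to the strong component of $t$ in $D-O_1$. Give $\top$ to the other vertices reachable from a good terminal in $D-O_1$. Give $\bot$ to all remaining vertices of $H$, including $\rho$.

Labels do not decrease along arcs of $D-O_1$, since a vertex that is reachable from a good terminal $t$ and reaches a good terminal lies in the strong component of $t$. So the label changes at most twice along a directed path avoiding $O_1$. Let $\Gamma_0$ consist of the edges of $K$ whose two sides have different labels. It follows that every $\gamma_t$ crosses $\Gamma_0$ at most $2h+4m_t+1$ times.

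Our certificate contains, for each edge of $\Gamma_0$, the edge item given by its two labels. These cost $c(O_1)$ in total. It also contains all terminal items, and waivers that we choose next.

\smallskip\noindent{\em The waivers.}
Let $N$ be a thin closed disc around the union of the disc bounded by $\sigma$ and the curves of the good terminals. The curve of a bad terminal leaves $N$ before its first crossing and never returns. Split it into a short initial piece inside $N$ and a main piece outside $N$, discarding a small part in between. Let $\cC$ be the family of main pieces.

Form $\Gamma$ from $\Gamma_0$ by erasing what lies inside $N$ and adding the boundary of $N$. Let $f_0$ be the interior of $N$. If $\Gamma$ is disconnected, repeatedly join two of its components by a new edge that avoids $\cC$. This is possible because disjoint open curves do not separate the sphere, and it splits no face. Every face of $\Gamma$ other than $f_0$ lies in a face of $\Gamma_0$ and so has a label.

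We check that all faces are within dual distance $4$ of $f_0$. The faces of $\Gamma_0$ correspond to the maximal connected sets of equally labelled vertices of $H$. If such a face meets $N$, then all its parts outside $N$ are adjacent to $f_0$. This covers the faces labelled by terminals and the face containing $\rho$. Any other face of $\Gamma_0$ remains a single face of $\Gamma$. If its label is $\top$, it is adjacent to a face labelled by a terminal. If its label is $*_v$, then by minimality of $O_1$ it is adjacent to a face labelled by $\top$ or by a terminal. If its label is $\bot$, it is adjacent to a face with a different label.

Let $\cC'$ be the rewiring given by Lemma~\ref{lem:rewire}. We will use one waiver at each end of a curve of $\cC'$, and one at the free end of each initial piece. Since $E(\cC)\le2\Sigma/M$ and $W(\cC)\le(2h+4)\Sigma$, the waivers cost at most
\[
(2C+1)\Sigma/M+\delta(2h+4)\Sigma\le\eta\Sigma .
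\]

\smallskip\noindent{\em The cancellation graph.}
Let $J$ be the plane graph formed by $\Gamma_0$, the good curves, the initial pieces, the curves of $\cC'$, and the part of $\sigma$ running through the starting points of $\gamma_{t_1},\dots,\gamma_{t_k}$ in order. Its vertices are the vertices of $\Gamma_0$, the ends of all these curves, and one point on each edge of $\Gamma_0$, which is the crossing if the edge has one. The maximum degree of $J$ is at most $4$.

The vertices of $J$ in $N$ are within radial distance $\cO(h+M)$ of the face containing the centre of $\sigma$. Deleting them leaves a minor of a graph obtained from $\Gamma+\cC'$ by subdividing edges and adding pendant vertices. By Lemma~\ref{lem:peel}, $\tw(J)$ is bounded in terms of $h$ and $\eta$.

Place each edge item at the chosen point of its edge, and each terminal item at the corresponding starting point on $\sigma$. Send vectors along the edges of $J$ as follows.
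\begin{itemize}
\setlength{\itemsep}{-2pt}
\item The item $(\alpha,\beta)$ on an edge from $p$ to $p'$ sends $\langle p';\alpha,\beta\rangle$ to $p'$ and $-\langle p;\alpha,\beta\rangle$ to $p$.
\item A part of a curve owned by $t$ that lies in a face labelled $\alpha$ carries $\langle t;t,\alpha\rangle$ in the direction of the curve.
\item The part of $\sigma$ from the $i$th to the $(i+1)$st starting point carries $[i]$.
\end{itemize}
Each edge carries a vector of norm at most $2$. At a vertex of $\Gamma_0$ the net outflow is zero, because the label differences telescope around it. At the final end of a good curve $\gamma_t$ it is zero, because the label there is $t$. At the other free ends it is the vector of a waiver, and we place that waiver there. At each edge item or terminal item it equals the vector of the item, apart from the two terms $-[0]$ and $[k]$.

Summing over all vertices shows that the items form a certificate. Summing over $Y\subseteq V(J)$ shows that the items in $Y$ add up to a vector of norm at most $2e(Y)+2$, where $e(Y)$ is the number of edges leaving $Y$.

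Take an optimal rooted tree decomposition of $J$. Attach each vertex of $J$ as a leaf to the highest node whose bag contains it, and make the tree binary by grouping children. If $Y$ is the set of these leaves below a node, then a single bag contains an end of every edge leaving $Y$. Hence $e(Y)\le4(\tw(J)+1)$. Discarding the leaves without items shows that the certificate is $(8\tw(J)+10)$-narrow.
\end{proof}

The algorithm applies Claim~\ref{cl:dp} with this $b$ and returns the sets of Claim~\ref{cl:sound}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rewire}}\label{sec:rewire}

We use one operation, called {\em mirroring} a face $g$. Break every chord in $g$ into two stubs. Then close up each resulting curve that has both ends in $g$, by joining its two ends with a new chord in $g$.

The new chords can be drawn disjointly. To see this, choose a closed disc in $g$ that meets the curves exactly in their ends in $g$, with these ends on its boundary. The curves to be closed are disjoint arcs in the complementary disc, and we reflect them into the first disc.

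Mirroring is a rewiring, and it never joins parts of different curves. It has the following effect.
\begin{itemize}
\setlength{\itemsep}{-2pt}
\item A closed curve splits into closed curves, each with at most one chord in $g$.
\item An open curve splits into such closed curves and at most two open curves. The open ones are subcurves of the original and have no chord in $g$.
\end{itemize}
When $\Gamma$ is a cycle, this is the familiar non-crossing cancellation of a word in a free group, which underlies the cancellation norm~\cite{BGKM}.

\begin{proof}[{\bf Proof of Lemma~\ref{lem:rewire}}]
The {\em level} of a face is its dual distance from $f_0$. An {\em $\ell$-run} is a subcurve all of whose chords lie in faces of level at least $\ell$. Let $G_\ell$ be $\Gamma$, subdivided at the crossings, together with the chords in faces of level at least $\ell$. Put $W=W(\cC)$, which no rewiring changes.

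We proceed in stages $\ell=r,r-1,\dots,1$. Stage $\ell$ changes chords only in faces of level $\ell$. After it, the following will hold for a constant $C_\ell$ depending only on $r$ and $\delta$.
\begin{itemize}
\setlength{\itemsep}{-2pt}
\item[(i)] Every $\ell$-run has at most $C_\ell$ crossings.
\item[(ii)] $\tw(G_\ell)\le C_\ell$.
\end{itemize}
For $\ell=r+1$, statement (i) is trivial and (ii) follows from Lemma~\ref{lem:peel}.

The parameters are fixed in the opposite order. For $\ell=1,\dots,r$, put $\delta_\ell=\delta/(2r\,a_1\cdots a_{\ell-1})$, let $d_\ell$ be given by Lemma~\ref{lem:td} for $\delta_\ell$, and put $a_\ell=1+2^{d_\ell+1}$.

\smallskip\noindent{\bf Stage $\ell$.}
Write $d=d_\ell$, and let $A$ be the set of faces of level $\ell$. Define a graph $L$ on $A$ by joining two distinct faces if some $(\ell+1)$-run leads from one to the other. Since the curves are disjoint, $L$ is planar. The chords have total weight at most $W$. So by Lemma~\ref{lem:td} there is a set $A_0\subseteq A$ such that $L-A_0$ has treedepth at most $d$ and the chords in faces of $A_0$ weigh at most $\delta_\ell W$. Put $A_1=A\setminus A_0$.

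The faces of $A_0$ together with the faces of level below $\ell$ induce a connected subgraph of the dual. Delete from $\Gamma$ the edges dual to a spanning tree of this subgraph. We obtain a connected plane graph $\Gamma'$ in which these faces are merged into one face $U$.

We now form an {\em auxiliary system} on $\Gamma'$. Erase the curves inside $U$, leaving stubs at their crossings with $\Gamma'$. Mirror $U$. Then mirror the faces of $A_1$ in an elimination order of $L-A_0$. In the auxiliary system:
\begin{itemize}
\item[($\dagger$)] each closed curve has at most one chord in each face of $A_1\cup\{U\}$, and open curves have no chords in these faces.
\end{itemize}

The result of the stage is the following system on $\Gamma$. In the faces of $A_1$ it has the auxiliary chords and stubs. In the faces of $A_0$ it has only stubs. All other faces are as they were before the stage. In every face the chords are disjoint, and each chord joins an entering crossing to a leaving crossing of the same owner. So this system is a rewiring.

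\begin{claim}\label{cl:ends}
If the ends weigh $E$ before the stage, they weigh at most $a_\ell E+2\delta_\ell W$ after it.
\end{claim}

\begin{proof}
The new ends in $A_0$ weigh at most $2\delta_\ell W$. Once $U$ has been mirrored, every open curve has an end outside $U$, and this end was present before the stage. So these open curves weigh at most $E$ in total.

Such a curve has no chord in $U$. Hence the faces of $A_1$ in which it has chords lie in one component of $L-A_0$. Mirroring the first face of that component leaves at most two open subcurves. For each of them, the faces of $A_1$ with its chords lie in one component of what remains after that face is deleted. By induction on the treedepth, at most $2^d$ open curves result. Their ends weigh at most $2^{d+1}E$ in total, and they include all ends in faces of $A_1$.
\end{proof}

\begin{claim}\label{cl:short}
Every auxiliary curve, and every $\ell$-run after the stage, has at most $C'=2^dC_{\ell+1}$ crossings.
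\end{claim}

\begin{proof}
Take an auxiliary curve and remove its chord in $U$, if it has one. By ($\dagger$), its chords in faces of $A_1$ lie in distinct faces. Consecutive ones are joined by $(\ell+1)$-runs, which the stage did not change. So these faces form a path in $L-A_0$, and there are fewer than $2^d$ of them. The curve thus consists of at most $2^d$ runs to which (i) applies for $\ell+1$. Every $\ell$-run containing a chord is part of an auxiliary curve, so the same bound holds for it.
\end{proof}

\begin{claim}\label{cl:tw}
After the stage, $\tw(G_\ell)$ is bounded in terms of $r$, $d$ and $C_{\ell+1}$.
\end{claim}

\begin{proof}
Let $G^*$ be $\Gamma'$ plus the auxiliary system. The faces merged into $U$ contain no chord of $G_\ell$. So the vertices of $G_\ell$ on their boundaries are within radial distance $2\ell+1$ of $f_0$. Deleting these vertices leaves a subgraph of $G^*$. By Lemma~\ref{lem:peel}, it suffices to bound $\tw(G^*)$.

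Let $\mathcal Q$ be the set of auxiliary curves that have a chord in a face of $A_1\cup\{U\}$. By ($\dagger$) and Claim~\ref{cl:short}, these are disjoint cycles of $G^*$ with at most $C'$ vertices each. If $\mathcal Q$ is empty, then $G^*\subseteq G_{\ell+1}$. Otherwise its curves cut the sphere into regions, whose adjacency graph is a tree.

Fix a region $R$. Each curve $Q$ on its boundary bounds a closed disc disjoint from $R$, which we call a {\em hole}. Let $G_R$ be the part of $G^*$ in the closure of $R$, together with a new vertex $z_Q$ in each hole, joined to all vertices of $Q$. This is a plane graph.

Let $g\in A_1\cup\{U\}$. Each curve of $\mathcal Q$ meets the disc $g$ in at most one chord, and the two sides of that chord in $g$ lie on opposite sides of the curve. So different pieces of $g$ lie in different regions, and $g\cap R$ is either empty or a single face of $G_R$. If a boundary curve of $R$ has a chord in $g$, then that chord lies on the boundary of $g\cap R$.

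If $U$ meets $R$, call the face $U\cap R$ the {\em centre}. Otherwise $U$ lies in a single hole, and the new vertex of that hole is the centre. We show that every nonempty face $g\cap R$ with $g\in A_1$ is within radial distance $6$ of the centre. The face $g$ shares an edge with a face of level $\ell-1$, and hence with $U$. Choose an interior point $p$ of this edge that lies on no curve.

\smallskip\noindent{\bf Case 1)} {\sl $p\in R$.} Then $g\cap R$ and $U\cap R$ share an edge.

\smallskip\noindent{\bf Case 2)} {\sl $p$ lies in the hole of a curve $Q$.} Both $g$ and $U$ meet the interior of this hole. Since $g$ also meets $R$, the curve $Q$ has a chord in $g$, and $g\cap R$ is within radial distance $3$ of $z_Q$. If $U$ meets $R$, the same is true of $U\cap R$. If it does not, then $z_Q$ is the centre.

\smallskip
Every boundary curve of $R$ has a chord in a face of $A_1\cup\{U\}$. Therefore all vertices on boundary curves, and all vertices $z_Q$, are within radial distance $11$ of the centre. Deleting them from $G_R$ removes every chord in these faces and leaves a subgraph of $G_{\ell+1}$. By Lemma~\ref{lem:peel}, $\tw(G_R)=\cO(C_{\ell+1}+1)$.

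In a tree decomposition of $G_R$, replace each $z_Q$ by the vertices of $Q$. Bag sizes grow by a factor of at most $C'$, and each boundary curve now lies in one bag. Gluing these decompositions along the tree of regions gives $\tw(G^*)=\cO(C'(C_{\ell+1}+1))$.
\end{proof}

Claims~\ref{cl:short} and~\ref{cl:tw} establish (i) and (ii). Let $\cC'$ be the system after stage $1$. It still avoids $f_0$, so $\Gamma+\cC'=G_1$ has treewidth at most $C_1$. By Claim~\ref{cl:ends},
\[
E(\cC')\le a_1\cdots a_r\,E(\cC)+\sum_{\ell=1}^r2\delta_\ell\,a_1\cdots a_{\ell-1}\,W=a_1\cdots a_r\,E(\cC)+\delta W .
\]
The lemma follows with $C=\max\{C_1,\,a_1\cdots a_r\}$.
\end{proof}

\section{Conclusion and Discussions}

\DMC{} has a PTAS on planar digraphs, for both vertex and arc costs. The reduction to cheap terminals and the layering work in every digraph, apart from the statements about embeddings. Planarity is needed only to solve a slab, where cuts become circulations and the rewiring lemma applies.

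The exponent of the running time grows very quickly with $1/\ve$, and we have not tried to control it. We leave open whether there is a scheme with running time $f(\ve)\,n^{\cO(1)}$, and whether Theorem~\ref{thm:main} extends to digraphs excluding a fixed minor. A positive answer to the second question would follow from an analogue of Lemma~\ref{lem:slab} that does not rely on duality.

{\footnotesize
\begin{thebibliography}{99}
\bibitem{Baker} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. {\em J. ACM} 41(1), 1994.
\bibitem{BHKM} M.~Bateni, M.~Hajiaghayi, P.~N. Klein and C.~Mathieu. A polynomial-time approximation scheme for planar multiway cut. {\em SODA}, 2012.
\bibitem{BGKM} M.~Brandenbursky, \'S.~Gal, J.~K\c{e}dra and M.~Marcinkowski. The cancellation norm and the geometry of bi-invariant word metrics. {\em Glasgow Math. J.} 58, 2016.
\bibitem{CFLP} R.~D. Carr, L.~K. Fleischer, V.~J. Leung and C.~A. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. {\em SODA}, 2000.
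\bibitem{CJ} C.~Chekuri and R.~Jain. Node-weighted multicut in planar digraphs. arXiv:2601.20038, 2026.
\bibitem{CM} C.~Chekuri and V.~Madan. Simple and fast rounding algorithms for directed and node-weighted multiway cut. {\em SODA}, 2016. arXiv:1507.04674.
\bibitem{CdV} \'E.~Colin de Verdi\`ere. Multicuts in planar and bounded-genus graphs with bounded number of terminals. {\em Algorithmica} 78, 2017.
\bibitem{DJPSY} E.~Dahlhaus, D.~S. Johnson, C.~H. Papadimitriou, P.~D. Seymour and M.~Yannakakis. The complexity of multiterminal cuts. {\em SIAM J. Comput.} 23(4), 1994.
\bibitem{DS} Z.~Dvo\v{r}\'ak and J.-S. Sereni. On fractional fragility rates of graph classes. {\em Electron. J. Combin.} 27(4), 2020.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. {\em Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{KS} K.~Kawarabayashi and A.~Sidiropoulos. Embeddings of planar quasimetrics into directed $\ell_1$ and polylogarithmic approximation for directed sparsest-cut. {\em FOCS}, 2021.
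\bibitem{Knuth} D.~E. Knuth. A generalization of Dijkstra's algorithm. {\em Inform. Process. Lett.} 6(1), 1977.
\bibitem{Le} H.~Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072, 2026.
\bibitem{Lee} E.~Lee. Improved hardness for cut, interdiction, and firefighter problems. {\em ICALP}, 2017.
\bibitem{NZ} J.~Naor and L.~Zosin. A 2-approximation algorithm for the directed multiway cut problem. {\em FOCS}, 1997; {\em SIAM J. Comput.} 31(2), 2001.
\bibitem{PP} J.~K. Park and C.~A. Phillips. Finding minimum-quotient cuts in planar graphs. {\em STOC}, 1993.
\bibitem{Racke} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. {\em STOC}, 2008.
\bibitem{RST} N.~Robertson, P.~Seymour and R.~Thomas. Quickly excluding a planar graph. {\em J. Combin. Theory Ser. B} 62(2), 1994.
\bibitem{Thorup} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. {\em J. ACM} 51(6), 2004.
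\end{thebibliography}}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:peel}}
\begin{proof}
By~\cite{RST}, a planar graph $G$ has a grid minor of side $\Omega(\tw(G))$. It therefore contains a subdivided wall of side $m=\Omega(\tw(G))$. For large $m$, choose two subwalls of side $\lfloor m/4\rfloor$, away from each other and from the perimeter. The interior of a wall has a unique embedding in the sphere, so the two subwalls occupy disjoint closed discs. The given vertex or face lies outside one of these discs.

If $m=\cO(a+1)$, there is nothing to prove. Otherwise the outer $a+1$ concentric cycles of that subwall separate the given vertex or face from a central wall of side $m/4-\cO(a+1)$. A radial path to the central wall uses a vertex of each of these disjoint cycles. So the central wall avoids $Y$, and $\tw(G-Y)\ge\Omega(m)-\cO(a+1)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:list}}
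\begin{proof}
The ellipsoid method decides in oracle-polynomial time whether a polyhedron is empty, given a separation oracle and a bound on the encoding length of its defining inequalities~\cite[Chapter~6]{GLS}. We run it with the following oracle. For a query $x\notin Q$, return a violated constraint of $Q$. For $x\in Q$, run the procedure, put its output on the list, and return the inequality $g\ge2$, which $x$ violates.

This is a valid oracle for the empty polyhedron. So after polynomially many queries the method reports that the polyhedron is empty. The same answers are valid for the polyhedron $Q'$ defined by the constraints of $Q$ and the inequalities $g\ge2$ on the list. Hence $Q'$ is empty, and every $x^*\in Q$ violates one of these inequalities.
\end{proof}

\end{document}
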